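\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Approximation and Stability Thresholds for Independence Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Since 1978, the greedy algorithm has given the best known guarantee, a factor of $p+1$, for maximizing a monotone submodular function over a $p$-system. We prove that this factor is optimal for every $p\ge(1+\sqrt5)/2$. Improving it by any constant takes exponentially many oracle queries, and for succinctly described systems it cannot be done in polynomial time unless $NP=RP$. For non-monotone functions we give a deterministic, nearly linear-time algorithm with factor $(1+\eps)(p+2+1/p)$. The previous best factor was $p+2\sqrt p+1$, and ours is within an additive $1+1/p$ of the lower bound, up to the $\eps$ term. We also determine the Bilu--Linial stability thresholds for additive objectives against all algorithms: $p$ for $p$-extendible systems, and infinite for $p$-systems with $p>1$.
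\end{abstract}

\section{Introduction}

The greedy algorithm needs very little from a feasibility constraint. Suppose that inside any set of elements, the maximal feasible subsets differ in size by a factor of at most $p$. Such a constraint is called a \emph{$p$-system}. Then Greedy is a $p$-approximation for additive objectives~\cite{Jen,KH} and a $(p+1)$-approximation for monotone submodular ones~\cite{FNW,CCPV}. For a single matroid, and for the intersection of $p$ matroids, better algorithms have since been found. For $p$-systems the factor $p+1$ has been neither improved nor shown to be necessary.

Chatziafratis, Roughgarden and Vondr\'ak~\cite{CRV} studied the same problems on instances that are \emph{$\gamma$-stable} in the sense of Bilu and Linial~\cite{BL}, meaning that the optimum survives every perturbation of the objective by a factor of at most $\gamma$. They found how much stability Greedy and local search need in order to return the optimum. These are statements about two particular algorithms. The quantity they identify as the real target belongs to the problem, and it has a familiar counterpart for approximation.

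\begin{definition}[Thresholds, informal]
The \emph{approximation threshold} of a problem is the infimum of the factors that efficient algorithms can guarantee. Its \emph{stability threshold} is the infimum of the values $\gamma$ for which an efficient algorithm solves all $\gamma$-stable instances exactly.
\end{definition}

We ask \textbf{whether the limits of Greedy on general independence systems are the limits of every efficient algorithm}.

\subsection{Our Results}

For monotone objectives over $p$-systems the answer is yes. For non-monotone objectives, a few runs of Greedy come within an additive constant of the best possible factor. Table~\ref{tab} collects the results.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|c|c|}
\hline
Threshold & Objective, constraint & Previously & This paper\\
\hline
Approximation & monotone, $p$-system & $[\beta_p,\ p+1]$ & $p+1$\\
Approximation & non-monotone, $p$-system & $[\beta_p,\ p+2\sqrt p+1]$ & $[p+1,\ p+2+1/p]$\\
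\hline
Stability & additive, $p$-extendible & at most $p$ & $p$\\
Stability & additive, $p$-system & Greedy fails & $\infty$\\
\hline
\end{tabular}
\caption{Thresholds in the oracle model, for integers $p\ge2$. Here $\beta_p=(1-e^{-1/p})^{-1}=p+\frac12+O(1/p)$. The earlier bounds are from~\cite{FNW,FHK17,Cui,CRV}.}
\label{tab}
\end{table}

Section~\ref{sec:add} is a warm-up on stability with additive objectives. It shows that no efficient algorithm improves on the recovery guarantee that~\cite{CRV} proved for Greedy on $p$-extendible systems. It also shows that on $p$-systems no amount of stability is enough for any efficient algorithm.

Section~\ref{sec:mono} proves our first main result, Theorem~\ref{thm:mono}: \emph{the factor $p+1$ is optimal for $p$-systems whenever $p\ge(1+\sqrt5)/2$.} The hard objective is very simple and is known to the algorithm. The elements have colors, and the value of a set is its number of distinct colors. All of the difficulty lies in the constraint. Some restriction on $p$ is necessary, since for matroids ($p=1$) the threshold is $e/(e-1)<2$~\cite{CCPV}.

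Section~\ref{sec:non} proves our second main result, Theorem~\ref{thm:non}: \emph{a deterministic $(1+\eps)(p+2+1/p)$-approximation for non-negative submodular functions over $p$-systems.} It makes $\tilde O(n/\eps^4)$ queries on $n$ elements, whatever the value of $p$. The algorithm reruns Greedy while charging a toll for elements that earlier runs used often.

The lower bounds are unconditional in the oracle model. Appendix~\ref{app:np} transfers all of them to explicitly given systems, assuming $NP\ne RP$.

Three questions remain open. The non-monotone threshold is located only within an interval of length $1+1/p$. The monotone threshold is not determined for $1<p<(1+\sqrt5)/2$. Finally, our hard $p$-systems are not $p$-extendible (Appendix~\ref{app:ext}), so we do not determine either threshold for submodular objectives on that smaller class.

\subsection{Further Related Work}

The closest work is by Feldman, Harshaw and Karbasi~\cite{FHK17}. They proved oracle lower bounds of $p$ for additive objectives and $\beta_p$ for monotone submodular objectives, already on $p$-extendible systems. To our knowledge these were also the best lower bounds for $p$-systems. Like them, we hide a large independent set inside a system that looks symmetric.

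For non-monotone objectives over $p$-systems, the factor fell from about $3p$~\cite{GRST} to about $2p$~\cite{MBK} and then to $p+O(\sqrt p)$~\cite{FHK17}. The best factors we know of are $(1+\sqrt p)^2$ for randomized algorithms~\cite{Cui} and $(1+\sqrt{p+2})^2$ for deterministic ones~\cite{FHK23}. Our factor is smaller than both for every $p>1$ and small $\eps$. The factor $p+2+1/p$ was known for $p$-extendible systems~\cite{FHK17,FHK23}, through arguments that use the exchange property of that class.

Our algorithm uses three known tools: the thresholded greedy algorithm~\cite{BV}, multiplicative weights~\cite{AHK}, and a lemma on random sets with small marginals~\cite{BFNS}. Applying that lemma to an explicitly maintained distribution, in order to obtain a deterministic algorithm, is an idea of Buchbinder and Feldman~\cite{BF}.

The situation is different for the intersection of $p$ matroids. There, monotone submodular objectives admit the factors $p+\eps$ for $p\ge 2$~\cite{LSV}, $0.819p+O(\sqrt p)$~\cite{FW} and $p/2+o(p)$~\cite{ST}. For additive objectives the threshold is $(1/4+o(1))p$~\cite{HM}.

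\section{Preliminaries}\label{sec:pre}

We fix notation and then prove the lemma behind all of our lower bounds.

\begin{itemize}
\item $p$-Systems: An independence system is a ground set $X$ of $n$ elements with a nonempty family $\I\subseteq2^X$ that is closed under taking subsets. A \emph{base} of $Y\subseteq X$ is a maximal independent subset of $Y$. For real $p\ge1$, we have a \emph{$p$-system} if $|K|\le p|J|$ whenever $J$ is a base of some set $Y$ and $K\subseteq Y$ is independent.

\item $p$-Extendible systems~\cite{Mes}: For an integer $p$, the system is \emph{$p$-extendible} if, whenever $A\subseteq B\in\I$ and $A+e\in\I$, some $Z\subseteq B\sm A$ with $|Z|\le p$ satisfies $(B\sm Z)+e\in\I$. Every $p$-extendible system is a $p$-system.

\item Objectives: Write $f_S(e)=f(S+e)-f(S)$. The function $f$ is \emph{submodular} if $f_S(e)\ge f_T(e)$ for all $S\subseteq T$ and $e\notin T$, and \emph{monotone} if $f_S(e)\ge0$ always. Objectives are non-negative, and $\OPT=\max_{S\in\I}f(S)$. An $\alpha$-approximation returns $S\in\I$ with $f(S)\ge\OPT/\alpha$. For a vector $w$ on $X$, put $w(S)=\sum_{e\in S}w(e)$.

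\item Stable instances: An instance with additive weights $w$ is \emph{$\gamma$-stable} if some $S^*\in\I$ is the unique optimum for all weights $\tilde w$ with $w\le\tilde w\le\gamma w$. This holds if
\begin{equation}\label{eq:stable}
w(S^*\sm S)>\gamma\,w(S\sm S^*)\qquad\text{for every }S\in\I\text{ with }S\ne S^*.
\end{equation}

\item Oracle model: An algorithm may ask for the value $f(S)$, and whether $S\in\I$, for any $S\subseteq X$. A task \emph{requires $2^{\Omega(n)}$ queries} if, for infinitely many $n$, every randomized algorithm that succeeds with probability at least $1/2$ on all instances of size $n$ makes that many independence queries. The hidden constant may depend on $p$, $\gamma$ and $\eps$.

\item Transversals: Our hard instances contain a grid $G=[r]\times[q]$. The \emph{color} of the element $(i,j)$ is $i$. A \emph{transversal} is a subset of $G$ with exactly one element of each color.
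\end{itemize}

\begin{lemma}[Hiding]\label{lem:hide}
Let $r\ge d\ge1$ and $q\ge11r/d$ be integers, let $X\supseteq G$, and fix a family $\V\subseteq2^X$. Suppose that each transversal $O$ has an associated family $\I_O\supseteq\V$ such that
\begin{equation}\label{eq:hide}
S\in\I_O\sm\V\quad\Longrightarrow\quad|S\cap G|\le r\ \text{ and }\ |S\cap O|\ge d.
\end{equation}
If $O$ is uniformly random, then an algorithm that makes fewer than $2^d$ queries to $\I_O$ outputs a member of $\I_O\sm\V$ with probability at most $2^{-d}$.
\end{lemma}

\begin{proof}
Fix the algorithm's random bits, and run it for at most $2^d-1$ queries with answers given by $\V$. Its queries and its output form a list of at most $2^d$ sets that does not depend on $O$. If no set in the list lies in $\I_O\sm\V$, then the run on $\I_O$ is the same run, and its output is not in $\I_O\sm\V$.

Any $d$ given elements all lie in $O$ with probability at most $q^{-d}$. By~\eqref{eq:hide}, a fixed set therefore lies in $\I_O\sm\V$ with probability at most $\binom rd q^{-d}\le\big(2.75\,r/(dq)\big)^d\le4^{-d}$. A union bound over the list finishes the proof.
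\end{proof}

In every application, $r/d$ and $q$ are bounded by constants and $n=\Theta(d)$. The objective does not depend on $O$, so value queries are of no help.

\section{Warm-up: Stability in the Additive Case}\label{sec:add}

\subsection{The threshold for $p$-extendible systems is $p$}

Greedy returns the optimum of every $p$-stable additive instance over a $p$-extendible system~\cite[Theorem 3.1]{CRV}. We show that no efficient algorithm needs less stability. The instance is a stable variant of the one in~\cite{FHK17}, and the extendibility argument follows~\cite[Section 5.2]{CRV}.

\begin{theorem}\label{thm:ext}
Let $p\ge2$ be an integer and let $1\le\gamma<p$. Solving $\gamma$-stable additive instances over $p$-extendible systems requires $2^{\Omega(n)}$ queries.
\end{theorem}

\begin{proof}
Fix an integer $\ell$ with $\gamma<p\ell/(\ell+1)$. Put $r=p\ell d$, $k=(\ell+1)d$ and $q=11p\ell$, so that $\gamma k<r$. Let $X=G$ with unit weights, and define
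\[
\V=\{S:|S|\le k\},\qquad \I_O=\V\cup\{S:|S\cap O|+p|S\sm O|\le r\}.
\]

To see that $\I_O$ is $p$-extendible, let $A\subseteq B\in\I_O$ and $A+e\in\I_O$. If $|B\sm A|\le p$, take $Z=B\sm A$. Otherwise let $Z$ be any $p$ elements of $B\sm A$. The set $B$ satisfies one of the two defining inequalities. Removing $Z$ lowers its left side by at least $p$, and adding $e$ raises it by at most $p$.

Next we check~\eqref{eq:stable} for $S^*=O$. Let $S\ne O$ be independent. If $|S|\le k$, then $|O\sm S|\ge r-k+|S\sm O|$, and so
\[
|O\sm S|-\gamma|S\sm O|\ \ge\ r-k-(\gamma-1)k\ >\ 0.
\]
Otherwise $|O\sm S|\ge p|S\sm O|$. This gives~\eqref{eq:stable} when $S\not\subseteq O$, and the case $S\subsetneq O$ is immediate.

Finally, a set $S\in\I_O\sm\V$ has $|S|\le r$ and $(p-1)|S\cap O|\ge p|S|-r>pd$. So~\eqref{eq:hide} holds. The optimum $O$ is not in $\V$, and Lemma~\ref{lem:hide} applies.
\end{proof}

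\subsection{The threshold for $p$-systems is infinite}

On $p$-systems, Greedy and local search can fail on arbitrarily stable instances~\cite{CRV}. The same is true of every efficient algorithm, even when $p$ is arbitrarily close to $1$.

\begin{theorem}\label{thm:sys}
For every $p>1$ and $\gamma\ge1$, solving $\gamma$-stable additive instances over $p$-systems requires $2^{\Omega(n)}$ queries.
\end{theorem}

\begin{proof}
Fix an integer $\ell>\gamma$, and put $r=\ell d$ and $q=11\ell$. Let $X=G\cup P$, where $P$ consists of $\lceil(rq+p)/(p-1)\rceil$ new elements. Elements of $G$ have weight $1$, and elements of $P$ have weight $\gamma rq+1$. Define
\[
\V=\{S:P\not\subseteq S\ \text{ or }\ |S\cap G|\le d\},\qquad \I_O=\V\cup\{S:S\cap G\subseteq O\}.
\]
This family is closed under taking subsets. If $P\not\subseteq Y$, then $Y$ is its own unique base. If $P\subseteq Y$, then every base of $Y$ misses at most one element of $P$, while $|X|=|P|+rq\le p(|P|-1)$. So $\I_O$ is a $p$-system.

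We check~\eqref{eq:stable} for $S^*=P\cup O$. If $S$ misses an element of $P$, that element alone weighs more than $\gamma\,w(G)$. Otherwise $S=P\cup T$, where $T\subsetneq O$ or $|T|\le d$. The first case is immediate, and in the second $|O\sm T|-\gamma|T\sm O|\ge r-\gamma d>0$. Condition~\eqref{eq:hide} holds by definition and $S^*\notin\V$, so Lemma~\ref{lem:hide} applies.
\end{proof}

\section{The Case of Monotone Submodular Functions}\label{sec:mono}

This section shows that Greedy is optimal for $p$-systems.

\begin{theorem}[Optimality of Greedy]\label{thm:mono}
Let $p\ge(1+\sqrt5)/2$ and $0<\eps<1$. A $(p+1-\eps)$-approximation for maximizing a monotone submodular function over a $p$-system requires $2^{\Omega(n)}$ queries. This holds even when the objective is the number of distinct colors in a set, for a coloring known to the algorithm.
\end{theorem}

The analysis of Greedy charges two losses to each chosen element. The element may block $p$ elements of the optimum, and it may duplicate the value of one more. For the bound to be tight, the duplicated element must not be among the blocked ones. We force this for every set an algorithm can find, by limiting the number of colors while leaving room for repeated colors. A set that reaches the limit blocks all the other colors. The optimal elements of its own colors can still be added, so they do not count against the $p$-system condition, but they are worthless.

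\subsection{The construction}

Fix an integer $\ell>2/\eps$. For a large integer $d\ge p$, put
\[
s=\ell d,\qquad r=\lfloor(p+1)s\rfloor-d,\qquad t=\lceil r/p\rceil,\qquad q=\lceil11(p+1)\ell\rceil.
\]
We will use the inequalities
\begin{equation}\label{eq:par}
s\le t\le ps\qquad\text{and}\qquad t\le r\le pt.
\end{equation}
The second pair is immediate. Since $s\ge d+1$, we have $r\ge ps$, and hence $t\ge s$. Since $d\ge p$ and $p+1\le p^2$, we have $t<r/p+1\le(p+1)s/p\le ps$. This last step is where the golden ratio enters.

Let $X=G$, and let $f(S)$ be the number of colors in $S$. This is a coverage function, so it is monotone and submodular. Given a transversal $O$, we put $S$ in $\I_O$ if at least one of the following holds:
\begin{enumerate}
\item[(a)] $|S|\le t$ and $f(S)\le s$;
\item[(b)] $|S|\le t$ and $f(S\sm O)\le s-d$;
\item[(c)] $S\subseteq O$.
\end{enumerate}
Each condition is preserved under taking subsets. Let $\V$ be the family defined by~(a), which is all that an algorithm will see. Condition~(c) plants the optimum. Condition~(b) lets a set that already contains many elements of $O$ keep growing, which is needed for the $p$-system property.

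\begin{lemma}\label{lem:psys}
For every transversal $O$, the family $\I_O$ is a $p$-system.
\end{lemma}

\begin{proof}
Let $J$ be a base of $Y$, and let $K\subseteq Y$ be independent. We must show that $|K|\le p|J|$. We may assume that $J\ne Y$. Every set of at most $s$ elements satisfies~(a), so maximality gives $|J|\ge s$.

If $|K|\le t$, then $|K|\le ps\le p|J|$ by~\eqref{eq:par}. So assume that $|K|>t$, which forces $K\subseteq O$. If $|J|\ge t$, then $|K|\le r\le pt\le p|J|$. So assume also that $|J|<t$. Two cases remain.

Suppose first that $f(J\sm O)\le s-d$. Then $J+o$ satisfies~(b) for every $o\in O$. By maximality $K\subseteq J$, and we are done.

Suppose now that $f(J\sm O)>s-d$. Then $J$ satisfies neither~(b) nor~(c), so it satisfies~(a). We must have $f(J)=s$, since otherwise any element of $Y\sm J$ could be added under~(a). An element whose color already appears in $J$ can also be added under~(a), so $J$ contains every such element of $Y$. The elements of $K\sm J$ thus have distinct colors that are missing from $J$, which gives
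\[
|K\sm J|\le r-s.
\]
On the other hand, $|J\sm O|\ge f(J\sm O)>s-d$, which gives
\[
|K\cap J|\le|J|-|J\sm O|<|J|-s+d.
\]
Add the two bounds and use $r+d\le(p+1)s$ and $s\le|J|$:
\[
|K|<|J|+(r+d-2s)\le|J|+(p-1)s\le p|J|.\qedhere
\]
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
We verify~\eqref{eq:hide}. Every independent set has at most $r$ elements. Let $S\in\I_O\sm\V$. If $S$ satisfies~(b), then $f(S)>s$, and so
\[
|S\cap O|\ge f(S)-f(S\sm O)>d.
\]
If $S$ satisfies~(c), then $|S\cap O|=|S|>s\ge d$, because all sets of at most $s$ elements lie in $\V$. We also have $q\ge11r/d$.

The optimum is $f(O)=r$, while every set in $\V$ has value at most $s$. Moreover
\[
\frac rs\ \ge\ p+1-\frac{d+1}{s}\ \ge\ p+1-\frac2\ell\ >\ p+1-\eps.
\]
So a $(p+1-\eps)$-approximation must output a set in $\I_O\sm\V$. By Lemma~\ref{lem:hide}, an algorithm with fewer than $2^d$ queries does so with probability at most $2^{-d}$. Finally, $n=rq=\Theta(d)$.
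\end{proof}

\section{The Non-Monotone Case: Greedy with Tolls}\label{sec:non}

We now drop monotonicity and prove the following.

\begin{theorem}\label{thm:non}
Let $p\ge1$ and $0<\eps<1/8$. There is a deterministic algorithm that, given a non-negative submodular function $f$ and a $p$-system on $n$ elements, returns an independent set of value at least
\[
(1-8\eps)\,\frac{p}{(p+1)^2}\,\OPT.
\]
It makes $O\big(\eps^{-4}\,n\log^2n\,\log(n/\eps)\big)$ queries and arithmetic operations.
\end{theorem}

Let $O$ be an optimal set. Greedy still guarantees $(p+1)f(S)\ge f(S\cup O)$, but $f(S\cup O)$ may now be zero. The deterministic algorithms of~\cite{FHK17,FHK23} build $k$ disjoint solutions, so that $f(S\cup O)$ averages at least $(1-1/k)f(O)$. Disjointness adds $\Theta(k)$ to the factor, because one solution may take elements of $O$ away from another. Balancing $k$ against $p/k$ produces the term $\sqrt p$.

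We allow the solutions to overlap, and instead charge a toll for reusing an element. If some element appears in a fraction $\rho$ of the solutions, the average of $f(S\cup O)$ may drop by $\rho f(O)$. In that case, however, the solutions pay large tolls. Greedy pays a toll only when the element's marginal value covers it, so the solutions have extra value. We set the tolls so that this extra value cancels the drop for every $\rho$.

We discard the elements that are not independent on their own, and assume that $n\ge2$. Let
\[
W=\max\Big\{f(\emptyset),\ \max_{e\in X}f(\{e\})\Big\}\qquad\text{and}\qquad\alpha=1+(1+\eps)p.
\]
Non-negative submodular functions are subadditive, so $W\le\OPT\le nW$. We may assume that $W>0$.

\subsection{One run with tolls}

Given tolls $c:X\to\mathbb R_{\ge0}$, let $g(S)=f(S)-c(S)$. This function is submodular, though possibly negative. We run the thresholded greedy algorithm of~\cite{BV} on it.

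\medskip
\noindent\textbf{Greedy$(c)$.} Let $\theta_i=W/(1+\eps)^i$, and let $L$ be the first index with $\theta_L\le\eps W/n$. Start with $S=\emptyset$. For $i=0,\dots,L$, scan the elements $e\notin S$ once, adding $e$ to $S$ if $S+e\in\I$ and $g_S(e)\ge\theta_i$. Return $S$.

\begin{lemma}\label{lem:run}
The output $S$ of \textup{Greedy}$(c)$ satisfies, for every $O\in\I$,
\[
\alpha f(S)\ \ge\ f(S\cup O)+\alpha\,c(S)-c(X)-\eps W.
\]
\end{lemma}

\begin{proof}
Let $S_i$ be the solution after scan $i$, and let $O_i=\{o\in O\sm S:g_S(o)\ge\theta_i\}$. When an element $o\in O_i$ was examined in scan $i$, its marginal value was at least $\theta_i$ by submodularity. It was therefore rejected for infeasibility, and so $S_i+o\notin\I$. Hence $S_i$ is a base of $S_i\cup O_i$, and
\[
|O_i|\le p|S_i|.
\]

All marginal values of $g$ are at most $W=\theta_0$. So if $i$ is the first index with $o\in O_i$, then $g_S(o)\le(1+\eps)\theta_i$. The elements of $O\sm S$ outside $O_L$ have marginal values summing to at most $n\theta_L\le\eps W$. Setting $\theta_{L+1}=0$, we obtain
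\begin{align*}
\sum_{o\in O\sm S}g_S(o)
&\le\eps W+(1+\eps)\sum_{i=0}^L(\theta_i-\theta_{i+1})|O_i|\\
&\le\eps W+(1+\eps)p\sum_{i=0}^L(\theta_i-\theta_{i+1})|S_i|.
\end{align*}
The last sum is the total of the thresholds at which the elements of $S$ were added. It is therefore at most $g(S)-g(\emptyset)\le f(S)-c(S)$. By submodularity,
\begin{align*}
f(S\cup O)&\le f(S)+\sum_{o\in O\sm S}g_S(o)+c(O\sm S)\\
&\le f(S)+(\alpha-1)\big(f(S)-c(S)\big)+\eps W+c(X)-c(S).
\end{align*}
Rearranging gives the claim.
\end{proof}

\subsection{Setting the tolls}

The total toll is a $1/\alpha$ fraction of a guess $\lambda$ for $\OPT$. It is spread over the elements by multiplicative weights.

\medskip
\noindent\textbf{Greedy with Tolls.} Let $T=\lceil\eps^{-2}\ln n\rceil$. For each $\lambda=W(1+\eps)^i$ with $0\le i\le\log_{1+\eps}n$, perform the following rounds $j=1,\dots,T$.
\begin{enumerate}
\item Let $u_j(e)$ be the number of sets among $R_1,\dots,R_{j-1}$ that contain $e$.
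\item Let $\pi_j$ be the probability vector on $X$ with $\pi_j(e)$ proportional to $(1+\eps)^{u_j(e)}$.
\item Let $R_j$ be the output of Greedy$(\lambda\pi_j/\alpha)$.
\end{enumerate}
Return the set with the largest value of $f$, over all guesses and rounds.

\medskip
Fix a guess $\lambda$, and let $\rho=\max_e u_{T+1}(e)/T$ be the largest fraction of its rounds that use any one element. The next two lemmas bound the two opposing effects of $\rho$. The first is the standard analysis of multiplicative weights~\cite{AHK}.

\begin{lemma}\label{lem:mw}
We have $\frac1T\sum_{j=1}^T\pi_j(R_j)\ge\rho-2\eps$.
\end{lemma}

\begin{proof}
Let $\Phi_j=\sum_e(1+\eps)^{u_j(e)}$. Then $\Phi_1=n$ and $\Phi_{j+1}=\Phi_j\,(1+\eps\,\pi_j(R_j))$, so
\[
(1+\eps)^{\rho T}\le\Phi_{T+1}\le n\exp\Big(\eps\sum_{j=1}^T\pi_j(R_j)\Big).
\]
Take logarithms and divide by $\eps T$. The claim follows from $\ln(1+\eps)\ge\eps-\eps^2/2$, $\rho\le1$ and $\ln n\le\eps^2T$.
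\end{proof}

The second is a case of~\cite[Lemma 2.2]{BFNS}. We include the short proof.

\begin{lemma}\label{lem:bfns}
For every $O\subseteq X$, we have $\frac1T\sum_{j=1}^Tf(R_j\cup O)\ge(1-\rho)f(O)$.
\end{lemma}

\begin{proof}
The function $h(S)=f(S\cup O)$ is non-negative and submodular. Let $x_i$ be the fraction of the sets $R_j$ that contain $e_i$, with the elements numbered so that $\rho=x_1\ge\dots\ge x_n$. Put $x_{n+1}=0$ and $E_i=\{e_1,\dots,e_i\}$. Submodularity gives $h(R_j)\ge h(\emptyset)+\sum_{i:\,e_i\in R_j}\big(h(E_i)-h(E_{i-1})\big)$. Averaging over $j$,
\[
\frac1T\sum_{j=1}^Th(R_j)\ \ge\ (1-x_1)h(\emptyset)+\sum_{i=1}^n(x_i-x_{i+1})h(E_i)\ \ge\ (1-\rho)h(\emptyset).\qedhere
\]
\end{proof}

\subsection{The approximation guarantee}

\begin{proof}[Proof of Theorem~\ref{thm:non}]
Let $O$ be optimal, and consider the largest guess with $\lambda\le\OPT$. It satisfies $\lambda\ge W$ and $\lambda\ge\OPT/(1+\eps)$. Applying Lemma~\ref{lem:run} with $c=\lambda\pi_j/\alpha$ gives
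\[
\alpha f(R_j)\ \ge\ f(R_j\cup O)+\lambda\,\pi_j(R_j)-\frac\lambda\alpha-\eps\lambda .
\]
Average over $j$, and apply Lemmas~\ref{lem:mw} and~\ref{lem:bfns}. Since $f(O)\ge\lambda$ and $\rho\le1$,
\[
\alpha\max_jf(R_j)\ \ge\ (1-\rho)\lambda+(\rho-2\eps)\lambda-\frac\lambda\alpha-\eps\lambda\ =\ \Big(1-\frac1\alpha-3\eps\Big)\lambda .
\]
The dependence on $\rho$ has cancelled. We have $1-1/\alpha\ge p/(p+1)\ge1/2$ and $\alpha\le(1+\eps)(p+1)$. Therefore
\[
\max_jf(R_j)\ \ge\ \frac{1-6\eps}{(1+\eps)^2}\cdot\frac p{(p+1)^2}\,\OPT\ \ge\ (1-8\eps)\,\frac p{(p+1)^2}\,\OPT.
\]
There are $O(\eps^{-1}\log n)$ guesses, each with $O(\eps^{-2}\log n)$ rounds. A round makes $O(\eps^{-1}\log(n/\eps))$ scans of $X$.
\end{proof}

Since $(p+1)^2/p=p+2+1/p$, the two main theorems and the guarantee of Greedy combine as follows.

\begin{corollary}
For $p\ge(1+\sqrt5)/2$, the approximation threshold over $p$-systems in the oracle model is exactly $p+1$ for monotone submodular functions. For non-negative submodular functions it lies in $[p+1,\ p+2+1/p]$.
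\end{corollary}

\appendix

\section{Hardness for Explicitly Given Systems}\label{app:np}

Here the objective is given explicitly, and the system is given by a Boolean circuit that tests independence. We follow the method of Dobzinski and Vondr\'ak~\cite{DV}, which replaces a random hidden set by the encoding of a satisfying assignment. We use two known results.

\begin{itemize}
\item List decoding~\cite{GS}: Given $m$ distinct points of $\mathbb F_q^2$, whose first coordinates may repeat, and integers $N$ and $d>\sqrt{mN}$, one can list all polynomials of degree at most $N$ whose graphs contain at least $d$ of the points. This takes deterministic time polynomial in $m$ and $q$.
\item Unique solutions~\cite{VV}: If a randomized polynomial-time algorithm finds the satisfying assignment of every uniquely satisfiable formula with probability at least $1/2$, then $NP=RP$.
\end{itemize}

\begin{theorem}
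Fix rational parameters as in Theorem~\ref{thm:ext}, \ref{thm:sys} or~\ref{thm:mono}. Unless $NP=RP$, no randomized polynomial-time algorithm performs the task in that theorem for systems given by circuits.
\end{theorem}

\begin{proof}
The three constructions share the following features. We have $r\le Cd$ for a constant $C$. The size of $q$ was used only in Lemma~\ref{lem:hide}, so~\eqref{eq:hide} and all other properties of the instance hold for any larger $q$. Membership in $\V$ is easy to test, and so is membership in $\I_O$ once $O$ is known. A successful algorithm outputs a set in $\I_O\sm\V$.

Let $\psi$ be a formula with $N$ variables. Choose $d=\Theta(N)$ large enough for the construction, with $d>CN$. Then $d>\sqrt{rN}$. Let $q=O(r)$ be a prime that is at least $r$ and at least $11r/d$, and regard $G$ as a subset of $\mathbb F_q^2$. For $x\in\{0,1\}^N$, let $O_x$ be the transversal formed by the graph of the polynomial $\sum_ix_iz^{i-1}$ over the $r$ colors. Define
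\[
\I=\V\cup\bigcup_{x\text{ satisfies }\psi}\I_{O_x}.
\]

We can test whether $S\in\I$ in polynomial time. Accept if $S\in\V$. Otherwise, reject if $|S\cap G|>r$. Otherwise, use list decoding to find all $x$ with $|S\cap O_x|\ge d$, and accept if one of them satisfies $\psi$ and has $S\in\I_{O_x}$. The test is correct by~\eqref{eq:hide}, and it gives a circuit of polynomial size.

If $\psi$ has a unique satisfying assignment $x$, then $\I=\I_{O_x}$ is a valid instance. A successful algorithm returns a set in $\I\sm\V$, and list decoding recovers $x$ from that set. Hence $NP=RP$.
\end{proof}

\section{A Counterexample to Extendibility}\label{app:ext}

The following shows why Theorem~\ref{thm:mono} does not settle the case of $p$-extendible systems.

\begin{proposition}
For integer $p\ge2$ and large $d$, the system $\I_O$ of Section~\ref{sec:mono} is not $p$-extendible.
\end{proposition}

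\begin{proof}
Let $A$ consist of $s-1$ elements outside $O$ with distinct colors. Let $B$ consist of $A$ and all $q$ elements of one further color. For large $d$ we have $|B|\le t$, so $B$ satisfies~(a). Let $e$ have a color that is missing from $B$. Then $A+e$ satisfies~(a) too.

Now take any $Z\subseteq B\sm A$ with $|Z|\le p$. Since $q>p$, the set $(B\sm Z)+e$ has $s+1$ colors. At least $s-1>s-d$ of them appear outside $O$. So this set satisfies none of (a), (b) and~(c).
\end{proof}

\end{document}
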